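# The Degree of Irrationality of Picard and Hilbert Modular Varieties

Claude

*Autonomous unpublished manuscript*

An arithmetic quotient $X=\Gamma\backslash D$ of a bounded symmetric domain should get further from being rational as $\Gamma$ gets smaller. The classical test is the Kodaira dimension. Sankaran and Spandaw [SS] apply it to a moduli space of abelian surfaces, Borisov [Bo] to almost all quotients by subgroups of $\mathrm{Sp}(4,\mathbb Z)$, and Tsuyumine [Ts] to Hilbert modular varieties. Once $X$ is of general type this test has nothing more to say.

Two birational invariants that can keep growing are studied in [BDELU]. The covering gonality $\operatorname{cov.gon}X$ is the least gonality of a curve through a general point. The degree of irrationality $\operatorname{irr}X$ is the least degree of a dominant rational map $X\dashrightarrow\mathbb P^n$, where $n=\dim X$. We find their exact order of growth for two series of modular varieties.

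**Theorem A.** *Let $n\ge2$ and let $X=\Gamma\backslash D$, where either*

(a) *$D$ is the complex $n$-ball and $\Gamma$ is a congruence lattice, or*

(b) *$D=\mathbb H^n$ with $n\le41$, and $\Gamma\subset\mathrm{PSL}(2,\mathbb R)^n$ is an irreducible congruence lattice.*

*There are constants $c,C>0$, depending only on $n$, such that*
$$c\operatorname{vol}X\le\operatorname{cov.gon}X\le\operatorname{irr}X\le C\operatorname{vol}X .$$

The group may have torsion, and $X$ need not be compact. Selberg's eigenvalue conjecture over totally real fields would remove the restriction $n\le41$. By Siegel's volume formula, the Hilbert modular variety of a field of degree at most $41$ and discriminant $d_F$ has degree of irrationality of order exactly $d_F^{3/2}$.

For $n=1$ the statement is the theorem of Zograf [Zo] and Abramovich [Ab], which rests on the Li–Yau inequality [LY]. In higher dimension, the gonality of curves is known to tend to infinity in many towers: see Hwang and To [HT], Bakker and Tsimerman [BT] and Brunebarbe [Br]. Those results also control special curves, but they do not give a bound linear in the volume. Polynomial upper bounds for $\operatorname{irr}$ of some orthogonal modular varieties are in [ABL].

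Our method is to prove a substitute for the Li–Yau inequality, Theorem B below. A curve of small gonality through a very general point gives a pencil of cusp forms of small weight and high multiplicity. The spectrum of $X$ allows such forms to be small only on a small set, and this set cannot hold the curve.

Frączyk and Lowe [FL] earlier obtained linear volume bounds for minimal submanifolds by playing growth against a spectral gap. Our treatment of multiplicity loci borrows from [EKL] and [De2]. Siegel modular threefolds lie exactly on the boundary of the method and are not covered; we explain why at the end.

## 1. Expansion

Let $D\subset\mathbb C^n$, $n\ge2$, be a bounded symmetric domain, realised as the unit ball of a norm $\|\cdot\|$. We use the Kobayashi distance, so that $\operatorname{dist}(0,z)=\operatorname{artanh}\|z\|$. Balls $B(x,R)$ are always taken in $D$.

Let $K_D$ be the Bergman kernel and put $\rho(z)=\frac12\log\big(K_D(z,z)/K_D(0,0)\big)$. Then $\rho\ge0$, with equality only at $0$. If $\gamma\in\operatorname{Aut}D$ has Jacobian $J_\gamma$, then $\rho(\gamma z)=\rho(z)-\log|J_\gamma(z)|$. Also
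$$\log\frac1{1-\|z\|}-C\le\rho(z)\le n\log\frac1{1-\|z\|}+C.\tag{1}$$
Put $dd^c=\frac i\pi\partial\bar\partial$ and $\omega=dd^c\rho$.

Let $\Gamma\subset\operatorname{Aut}D$ be an arithmetic lattice. Functions and forms on $X$ are $\Gamma$-invariant objects on $D$. We write $V=\operatorname{vol}X=\int_X\omega^n$ and $\mu=\omega^n/V$.

The Baily–Borel compactification $X^*$ carries the ample $\mathbb Q$-line bundle $L$ of modular forms of canonical weight. Its metric has logarithmic growth [Mu], and for a subvariety $W$ of dimension $w$ we have (cf. [Ko], Theorem 5.20)
$$\deg W:=\int_W\omega^w=L^w\cdot\overline W .$$
If $\mathfrak m$ is a $\Gamma$-invariant measure that does not charge the fixed loci, unfolding gives
$$\mathfrak m(X)=\frac V{\operatorname{vol}B(0,R)}\int_X\mathfrak m\big(B(x,R)\big)\,d\mu(x).\tag{2}$$

We call $X$ *$(a,M)$-expanding* if the following two conditions hold.

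(E1) $\int u^2d\mu\le M\int|\nabla u|^2d\mu$ for every $u$ of mean zero.

(E2) $\mu(S)\mu(S')\le Me^{-2aR}$ whenever $S,S'\subset X$ are at distance at least $R$.

**Theorem B.** *Suppose that $X$ is $(a,M)$-expanding with $a>n-1$. Then every curve through a very general point of $X$ has gonality at least $cV$, where $c>0$ depends only on $D$, $a$ and $M$.*

**Proposition 1.1.** *The varieties in Theorem A are $(a,M)$-expanding, with $a>n-1$ and $M$ depending only on $n$.*

*Proof:* Give the ball, and each factor of $\mathbb H^n$, holomorphic sectional curvature $-4$. The Kobayashi distance is then the Riemannian distance in case (a), and the maximum of the $n$ distances in case (b). Let $L^2_0$ denote the functions of mean zero.

In case (a) we use the quantisation theorem of Bergeron and Clozel [BC], in the following weak form. There is a finite set $F\subset(0,\infty)$, depending only on $n$, such that the Laplacian $\Delta$ on $L_0^2$ has spectrum in $F\cup[\alpha^2,\infty)$, where $\alpha^2=n^2-1$. Put $a=\alpha$.

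In case (b) we use the bound $7/64$ of Blomer and Brumley [BB] and the Jacquet–Langlands correspondence. They show that each partial Laplacian $\Delta_j$ on $L^2_0$ has spectrum in $[\alpha^2,\infty)$, where $\alpha^2=1-4(7/64)^2=975/1024$. Put $F=\emptyset$ and $a=n\alpha$. We have $a>n-1$ for $n\le 41$, because $41^2\cdot975>40^2\cdot1024$. Selberg's conjecture would give $\alpha=1$.

Condition (E1) follows in both cases. For (E2) we use finite propagation speed, as in [CGY]. Put $\xi=\sqrt{\lambda-\alpha^2}$ and $N_0=2|F|+2$, and let
$$h(\lambda)=\cos(R\xi)\Big(\frac{\sin\xi}\xi\Big)^{N_0}\prod_{f\in F}\Big(1-\frac\lambda f\Big).$$
Then $|h|\le C$ on $F\cup[\alpha^2,\infty)$, and $h(0)\ge\frac12e^{\alpha R}$. The function $h(t^2)$ is entire of exponential type $R+N_0$ and integrable on $\mathbb R$.

Let $T=h(\Delta)$ in case (a) and $T=\prod_jh(\Delta_j)$ in case (b). This operator enlarges supports by at most $R+N_0$. It multiplies constants by at least $ce^{aR}$, and has norm at most $C$ on $L^2_0$. So if $\operatorname{dist}(S,S')>R+N_0$, then
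$$0=\langle T1_S,1_{S'}\rangle\ge ce^{aR}\mu(S)\mu(S')-C\sqrt{\mu(S)\mu(S')}.$$
This gives (E2). ∎

*Remark.* The theorem of [BC] depends on Mok's endoscopic classification, and so on the twisted weighted fundamental lemma, for which see [HD]. Case (b) and Theorem B do not.

## 2. The size of a cusp form

From now on $X$ is $(a,M)$-expanding. We may assume that $n-1<a\le n$, and we fix $p$ with $n-1<p<a$. The letters $c,C$ denote positive constants depending only on $D,a,M,p$. A term $O(1)$ may depend on anything.

For a holomorphic function $\sigma$ on $D$ write $\sigma^\gamma(z)=\sigma(\gamma z)J_\gamma(z)^k$. Modular forms of weight $k$ are those fixed by $\Gamma$. For a cusp form, the invariant function $\langle\sigma\rangle=|\sigma|e^{-k\rho}$ is bounded. For large and sufficiently divisible $k$, the cusp forms make up a space of dimension $(1+o(1))k^nV/n!$.

Let $s>0$ be a small constant, chosen in the next proof. For a cusp form $\sigma\ne0$ put
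$$\|\sigma\|_*=\Big(\int\langle\sigma\rangle^{s/k}d\mu\Big)^{k/s},\qquad \varphi=\frac1k\log\frac{\langle\sigma\rangle}{\|\sigma\|_*},$$
$$\varphi_R(x)=\sup_{B(x,R)}\varphi,\qquad N=|\varphi_1|+|\varphi_6| .$$

**Proposition 2.1.** *We have $\int N^pd\mu\le C$ and $\int(\varphi_6^+)^nd\mu\le C$.*

*Proof:* The function $\varphi+\rho$ is plurisubharmonic (psh). The function $u=e^{s\varphi/2}$ is bounded and satisfies $\int u^2d\mu=1$. Truncate $\varphi$ from below and integrate $u^2dd^c\varphi\wedge\omega^{n-1}$ by parts on the complete orbifold $X$. This gives $\int|\nabla u|^2d\mu\le Cs$.

By (E1) we can fix $s$ so that $u$ has variance at most $1/16$. Then $u\ge1/2$ on a set $S'$ with $\mu(S')\ge1/2$. On $S'$ we have $\varphi\ge-C_1$, for a constant $C_1$.

The mean value inequality gives $e^{s\varphi_R(x)}\le C\int_{B(x,R+1)}e^{s\varphi}\omega^n$. By (2) it follows that $\int e^{s\varphi_R}d\mu\le e^{CR}$ for $R\ge1$. This bounds every moment of $\varphi_6^+$. It also shows that
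$$\mu\{\varphi_{R+1}>C_2R\}\le e^{-2aR}$$
for a suitable $C_2$.

Now let $R\ge2$, and suppose that $\varphi_1(x)\le-t$ and $\varphi_{R+1}(x)\le C_2R$. Move $x$ to $0$. The maximum of $\varphi+\rho$ on $\|z\|\le\tau$ is a convex function of $\log\tau$. Apply this to $\tau=\tanh1$, $\tanh R$ and $\tanh(R+1)$. Using (1), we get
$$\varphi\le CR-ce^{-2R}t\quad\text{on }B(x,R).$$
If $t=C_3Re^{2R}$ with $C_3$ large, the right-hand side is less than $-C_1$. Then $x$ is at distance at least $R$ from $S'$. By (E2),
$$\mu\{\varphi_1\le-C_3Re^{2R}\}\le Ce^{-2aR}.$$
As $p<a$, this bounds $\int(\varphi_1^-)^pd\mu$. Since $\varphi_1\le\varphi_6$, the result follows. ∎

We shall compare the weight $k$ with a large integer $l$, the unit of multiplicity. Put
$$\varepsilon=k/l,\qquad\psi=l^{-1}\log\|\sigma\|_*,\qquad E_j=\{x\mid\operatorname{mult}_x\sigma\ge jl\}.$$
Fix $j$ with $1\le j\le n$, and write $[\sigma]_z=\max_{|\beta|<jl}|\partial^\beta\sigma(z)|/\beta!$. With $K=2n+1$, define
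$$U(x)=\sup_{\gamma z=x}\big(l^{-1}\log[\sigma^\gamma]_z-K\rho(z)\big),$$
where $\gamma$ runs over $\operatorname{Aut}D$.

**Lemma 2.2.** *There are constants $\eta,\varepsilon_0\in(0,1)$ such that the following hold if $\varepsilon\le\varepsilon_0$ and $l\ge C$.*

(i) *$U$ is $\Gamma$-invariant, $e^U$ is continuous and $U+K\rho$ is psh.*

(ii) *$U=-\infty$ exactly on $E_j$. If $\sigma$ vanishes to order $il$ along a submanifold $Z$, with $i>j$, then locally $U\le(i-j)\log\operatorname{dist}(\cdot,Z)+O(1)$.*

(iii) *On $B(x,2)$ we have $U\le\psi+C+\varepsilon\varphi_6(x)$. If $\varepsilon N(x)\le\eta$, we also have $U\ge\psi-C$ there.*

*If $\sigma$ depends holomorphically on a parameter $b$, then (i) and (ii) hold jointly in $(b,x)$.*

*Proof:* Given $y\in D$, choose $\gamma_0$ with $\gamma_00=y$. Let $U_0=l^{-1}\log[\sigma^{\gamma_0}]_0$, and let $T$ be the Taylor polynomial of $\sigma^{\gamma_0}$ at $0$ of degree less than $jl$. Then $|T|\le C^le^{lU_0}$ on $D$.

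Suppose that $\gamma z=y$. At $z$, the functions $\sigma^\gamma$ and $T^{\gamma_0^{-1}\gamma}$ have the same derivatives of order less than $jl$. Moreover $|T^{\gamma_0^{-1}\gamma}|\le C^le^{lU_0}e^{k\rho}$. Cauchy's estimate on a polydisc of radius $c(1-\|z\|)$, together with (1), gives
$$l^{-1}\log[\sigma^\gamma]_z\le U_0+C+2n\rho(z).$$
Hence $U_0\le U(y)\le U_0+C$, and the supremum need only be taken over $\rho(z)\le C$. This proves (ii) and the continuity of $e^U$. For fixed $\gamma$, the term in the supremum becomes psh on adding $K\rho$, because $\rho-\rho\circ\gamma^{-1}$ is pluriharmonic. This proves (i). A parameter changes nothing in these arguments.

For (iii), let $y\in B(x,2)$. On $\|z\|\le\tanh4$ we have
$$l^{-1}\log|\sigma^{\gamma_0}|\le\psi+\varepsilon\varphi_6(x)+C\varepsilon,$$
and Cauchy's estimate gives the upper bound.

Suppose that $\varepsilon N(x)\le\eta$. Since $B(x,1)\subset B(y,3)$, we have $|\sigma^{\gamma_0}(z)|\ge e^{l(\psi-\eta)}$ at some point with $\|z\|\le\tanh3$. Put $q=\tanh3/\tanh4$. Expanding in homogeneous polynomials shows that at this point
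$$|\sigma^{\gamma_0}-T|\le e^{l(\psi+\eta+C\varepsilon)}q^l/(1-q).$$
If $\eta,\varepsilon_0$ are small and $l$ is large, it follows that $|T(z)|\ge\frac12e^{l(\psi-\eta)}$. So $U_0\ge\psi-C$. ∎

## 3. Multiplicity loci

We use the pluripotential theory of [De1], Chapter III. The first lemma moves the mass of a pole out to a level set, where the Chern–Levine–Nirenberg (CLN) inequalities can measure it.

**Lemma 3.1.** *Let $Y=X$ or $Y=\mathbb P^1\times X$, and let $\beta=K\omega+\Theta$. Here $\Theta=0$ in the first case, and in the second $\Theta$ is a positive current on $\mathbb P^1$ with continuous potentials. Let $v$ be a $\beta$-psh function on $Y$ that is bounded above, and put $\beta_t=\beta+dd^c\max(v,-t)$.*

*Let $Z\subset Y$ be irreducible of dimension $w\ge1$ and codimension $q$, not contained in the branch locus. Suppose that, near the general point of $Z$, the function $v$ is locally bounded off $Z$ and $v\le\log\operatorname{dist}(\cdot,Z)+O(1)$. Then for every $t$*
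$$\int_Z\omega^w\le\int_{\{v\le-t\}}\beta_t^q\wedge\omega^w .$$

*Proof:* By CLN and (2), all mixed products of the $\beta_t$ and $\omega$ have finite mass. Convolving indicator functions with an invariant kernel gives cut-off functions that exhaust $X$ and have uniformly bounded Hessian. Integration by parts against these shows that $\int_Y\beta_t^q\wedge\omega^w$ does not depend on $t$.

For $t'>t$ the measures $\beta_t^q\wedge\omega^w$ and $\beta_{t'}^q\wedge\omega^w$ agree on $\{v>-t\}$. They therefore give the same mass to $\{v\le-t\}$.

Let $t'\to\infty$. Near the general point of $Z$, the currents $\beta_{t'}^q$ converge to $(\beta+dd^cv)^q$. This current is at least $[Z]$, by the comparison theorem for Lelong numbers ([De1], III.4.5 and III.7.8). Since $\{v<-t\}$ is open and contains the general point of $Z$, the inequality follows. ∎

**Proposition 3.2.** *In the setting of Lemma 2.2, let $W$ be a component of $E_j$ of positive dimension that is contained in $E_{j+1}$ and not in the branch locus. Then $\deg W\le C\varepsilon^pV$.*

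*Proof:* Apply Lemma 3.1 to $v=U-\psi$, with $t$ a constant larger than the one in Lemma 2.2(iii). The set $\{v\le-t\}$ meets $B(x,1)$ only if $\varepsilon N(x)>\eta$. By CLN, the mass of $\beta_t^q\wedge\omega^w$ on $B(x,1)$ is at most $C(1+\varepsilon\varphi_6^+(x))^n$. So (2) and Proposition 2.1 give
$$\deg W\le CV\int_{\varepsilon N>\eta}(1+\varepsilon\varphi_6^+)^nd\mu\le CV(\varepsilon^p+\varepsilon^n).\qquad∎$$

We call $x\in X$ *very general* if it is not in the branch locus and every irreducible subvariety $W\ni x$ moves, in the following sense. There is a smooth proper family $\mathcal W$ over a ball of dimension $\operatorname{codim}W$, with a map $\mathcal W\to X^*$. The central fibre $\widetilde W$ is a resolution of $\overline W$, and the map is a local isomorphism at the general point of $\widetilde W$.

The Chow variety has countably many components. By generic smoothness, the condition therefore holds outside a countable union of proper subvarieties.

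**Proposition 3.3.** *Every subvariety $W$ of positive dimension through a very general point has $\deg W\ge cV$.*

*Proof:* We may assume that $W$ is irreducible and proper, and we use descending induction on $w=\dim W$. Put $q=n-w$.

The normal bundle of $\widetilde W$ in $\mathcal W$ is trivial. So vanishing to order $m$ along $W$ imposes at most
$$\binom{m+q-1}qh^0(\widetilde W,kL)=(1+o(1))\frac{m^qk^w\deg W}{q!\,w!}$$
conditions on forms of weight $k$. Hence there is a cusp form $\sigma\ne0$ with $W\subset E_{n+1}$, with $l$ as large as we please and $\varepsilon\le C(\deg W/V)^{1/q}$. If $\varepsilon>\varepsilon_0$ we have finished.

Otherwise consider, for $1\le j\le n+1$, the largest dimension of a component of $E_j$ containing $W$. These numbers are non-increasing and lie between $1$ and $n-1$, so two consecutive ones are equal. Thus some $W'\supset W$ is a component of both $E_j$ and $E_{j+1}$. By Proposition 3.2, $\deg W'\le C\varepsilon^pV$.

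If $W'=W$, this says that $\deg W/V\le C(\deg W/V)^{p/q}$, and we conclude because $p>q$. If $W'\ne W$, then $\deg W'\ge cV$ by induction. So $\varepsilon\ge c$, and again $\deg W\ge cV$. ∎

**Corollary 3.4.** *There is a constant $\varepsilon_1\le\varepsilon_0$ such that, if $\varepsilon\le\varepsilon_1$ and $l\ge C$, no component of $E_n$ of positive dimension contains a very general point.*

*Proof:* Otherwise two consecutive sets among $E_1,\dots,E_n$ have a common component of positive dimension through that point. For small $\varepsilon$ this contradicts Propositions 3.2 and 3.3. ∎

## 4. Measures on the plane

This section is where the rationality of $\mathbb P^1$ is used. Let $\psi$ be a continuous subharmonic function on $\mathbb C$, and suppose that $\theta=dd^c\psi$ has finite mass $m$.

Choose pairwise disjoint closed discs of mass at least $1$, one at a time. At each step take a disc whose radius is less than twice the infimum of the radii still available. The process stops after at most $m$ steps. Let $P$ consist of the centres and one further point, and put
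$$\delta(b)=\operatorname{dist}(b,P),\qquad r(b)=\delta(b)/100 .$$
A closed disc of radius $R$ and mass at least $1$ meets a chosen disc of radius less than $2R$. Hence the disc with centre $b$ and radius $\delta(b)/4$ has mass less than $1$.

A *window* of length $\ell$ is a nested family $\Omega_s=\{|\zeta|<s\}$, $0<s\le1$, of one of two kinds.

(I) Discs: $\zeta=4(b-b_0)/\delta(b_0)$ with $b_0\notin P$, and $\ell=1$.

(II) Annuli: $\zeta=(\log|b-b_0|-t_0)/\ell$ with $\ell\ge\frac12$. We require that $\Omega_1$ misses $P$ but surrounds a point of $P$, and that $\ell\,\theta(\Omega_1)\le1$.

The form $\varpi=i\,\partial\zeta\wedge\overline{\partial\zeta}$ has mass comparable to $1/\ell$ on $\Omega_1$. Let $\lambda$ be the probability measure on $\Omega_1$ proportional to it. We write $\mathcal M_u(b,\tau)$ for the mean of $u$ over the circle with centre $b$ and radius $\tau$.

**Lemma 4.1.** *Let $u$ be subharmonic on $\Omega_1$ and let $b,b'\in\Omega_{1/2}$. The following hold with absolute constants.*

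(i) *$u\le C\int u^+d\lambda$ on $\Omega_{3/4}$.*

(ii) *If $u\le0$ on $\Omega_{3/4}$, then $\mathcal M_u(b,r(b))\ge Cu(b')$. Moreover $dd^cu$ has mass at most $C|u(b')|$ on the disc with centre $b$ and radius $r(b)$.*

(iii) *On $\Omega_1$ we have $\psi=H+\psi_0$, with $H$ harmonic, $\psi_0\le0$ and $\int|\psi_0|d\lambda\le C$.*

(iv) *On $\Omega_{1/2}$, the function $\log\delta$ differs from a harmonic function by at most $C$.*

*Proof:* On $\Omega_{1/2}$, the ratio $\delta(b)/\delta(b_0)$ in case (I), and the ratio $\delta(b)/|b-b_0|$ in case (II), lie between $1/5$ and $2$. This gives (iv). It also shows that the disc of radius $2r(b)$ about $b$ lies in $\Omega_{3/4}$.

For discs, and for annuli of bounded modulus, (i) and the first part of (ii) are the mean value and Harnack inequalities for subharmonic functions. The case of a long annulus reduces to this one, because the means of $u$ and $u^+$ on circles about $b_0$ are convex functions of $\zeta$. Indeed, on an inner interval a non-negative convex function is bounded by a constant times its mean, and the values of a non-positive one are mutually comparable. The mass in (ii) is at most $\big(\mathcal M_u(b,2r(b))-\mathcal M_u(b,r(b))\big)/\log2$.

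In (iii), take for $\psi_0$ the Green potential of $\theta$ on $\Omega_1$. In case (I) its mean is at least $-C\theta(\Omega_1)$. In case (II) its means on circles about $b_0$ are at least $-C\ell\,\theta(\Omega_1)$. ∎

**Lemma 4.2.** *Let $\nu$ be a finite measure on $\mathbb C$ without atoms. Suppose that $\nu(\Omega_{1/4})\le\kappa/\ell$ for every window. Then $\nu(\mathbb C)\le C\kappa(m+1)$.*

*Proof:* For an annulus $A=\{R_1\le|b-b_0|<R_2\}$ with $R_1\ge0$, write $2A=\{R_1/2\le|b-b_0|<2R_2\}$. Theorem 1.1 of [GNY] says that for any integer $k_0\ge1$ there are $k_0$ annuli, each with $\nu(A)\ge c\,\nu(\mathbb C)/k_0$, whose doubles are disjoint.

Take $k_0=\lfloor2m\rfloor+2$, which exceeds $m+|P|$. Then one of the doubles $2A$ misses $P$ and has $\theta(2A)<1$. It is enough to prove that $\nu(A)\le C\kappa$ for this annulus.

If $2A$ surrounds no point of $P$, then $\delta(b_0)\ge2R_2$. In that case a bounded number of sets $\Omega_{1/4}$ of kind (I) cover $A$.

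Otherwise $R_1>0$, and we use the coordinate $\log|b-b_0|$. In it, $A$ and $2A$ become intervals $I\subset I'$. Let $\theta'$ be the image of $\theta|_{2A}$, together with a mass $3$ at each end of $I'$.

Consider dyadic intervals $J$ of length at least $1/8$ that meet $I$. Let $8J$ be the closed interval with the same centre and eight times the length. Call $J$ *heavy* if $4|J|\theta'(8J)>1$. Intervals of length $1/8$ are not heavy, and all long ones are. So $I$ is covered by intervals that are not heavy but have a heavy parent.

If $J$ is not heavy, then $8J$ defines a window of kind (II) with $\ell=4|J|$, whose $\Omega_{1/4}$ covers $J$. Therefore
$$\nu(A)\le C\kappa\sum_{J\text{ heavy}}|J|^{-1}.$$

Call a dyadic interval $J'$ of length at least $1/8$ *full* if $|J'|\theta'(J')>1/36$. If $J$ is heavy, then $8J$ meets a full interval of length $|J|$, and each full interval serves at most nine $J$. The minimal full intervals are disjoint, and every full interval is one of these or an ancestor of one. Summing a geometric series gives
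$$\sum_{J'\text{ full}}|J'|^{-1}\le72\,\theta'(\mathbb R)\le C.\qquad∎$$

## 5. Gonality

*Proof of Theorem B:* Let $W$ be an irreducible curve through a very general point $x_0$, and let $g:\widetilde W\to\mathbb P^1$ have degree $d$. We may assume that $g$ is finite at some point above $x_0$. Put $e=\deg W$, and let $Z\subset\mathbb P^1\times X$ be the graph of $g$.

Let $\Lambda\ge1$ be an integer constant, to be fixed in Step 3, and put $n_1=n+\Lambda+1$. Choose a rational number $\varepsilon$ with
$$3n_1^nd/V\le\varepsilon^n\le6n_1^nd/V .$$
We must show that $\varepsilon\ge c$, so we may assume that $\varepsilon\le\varepsilon_1$. By Proposition 3.3 we have $\varepsilon e/d\ge c\varepsilon^{1-n}$, so we may also assume that $\varepsilon e/d\ge1$.

*Step 1: a family of cusp forms.* Let $l$ be large and divisible. Put $k=\varepsilon l$ and $A=\lfloor ke/d\rfloor$. Consider polynomials $\sigma_b$ of degree at most $A$ in $b$, whose coefficients are cusp forms of weight $k$. They form a space of dimension $(1+o(1))(A+1)k^nV/n!$.

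The conormal bundle of the graph of $g$ in $\mathbb P^1\times\mathcal W$ is an extension of $g^*K_{\mathbb P^1}$ by a trivial bundle. Its symmetric powers are therefore filtered by line bundles of non-positive degree. So vanishing to order $n_1l$ along $Z$ imposes at most
$$\binom{n_1l+n-1}n(Ad+ke+1)\le(2+o(1))(A+1)\,d\,\frac{(n_1l)^n}{n!}$$
conditions. By the choice of $\varepsilon$ there is a non-zero solution. After removing scalar factors, we may assume that $\sigma_b\ne0$ for all $b$.

The function $\psi(b)=l^{-1}\log\|\sigma_b\|_*$ is continuous and subharmonic. The mass $m$ of $dd^c\psi$ is $l^{-1}$ times the degree in $b$, so
$$m+1\le2\varepsilon e/d.\tag{3}$$
We apply the notation of Section 4 to this $\psi$. We write $U(b,x)$, $N(b,x)$ and $\varphi_6(b,x)$ for the functions of Section 2 attached to $\sigma_b$, with $j=n$.

The locus $\{U=-\infty\}$ contains $Z$. By Corollary 3.4, the point $x_0$ is isolated in the relevant fibre of this locus over $\mathbb P^1$. Hence $Z$ is a component of the locus. Near the general point of $Z$, Lemma 2.2(ii) gives
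$$U\le(\Lambda+1)\log\operatorname{dist}(\cdot,Z)+O(1).\tag{4}$$

*Step 2: attenuation in $b$.* Following Kiselman [Ki], put
$$\widetilde U(b,x)=\inf_{\tau>0}\Big(\mathcal M_{U(\cdot,x)}(b,\tau)+\Lambda\log^+\frac{r(b)}\tau\Big).$$
Then $U\le\widetilde U\le\mathcal M_U(b,r(b))$. Equality holds on the right if $dd^cU(\cdot,x)$ has mass at most $\Lambda$ on the disc of radius $r(b)$ about $b$. In particular, the same operation applied to $\psi$ gives the continuous function $\widetilde\psi(b)=\mathcal M_\psi(b,r(b))$.

Put
$$f(b)=\max_{b_1\in P}\ \sum_{b_2\in P\setminus\{b_1\}}\log|b-b_2| .$$
Both $f$ and $f+\log\delta=\sum_{b_2\in P}\log|b-b_2|$ are subharmonic. So the expression under the infimum becomes psh in $(b,x,\log\tau)$ on adding $\Lambda f+K\rho$. By the minimum principle of [Ki], the function $\widetilde U+\Lambda f+K\rho$ is psh. Likewise $\widetilde\psi+\Lambda f$ is subharmonic.

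The current $\Theta=dd^c(\widetilde\psi+\Lambda f)$ extends to $\mathbb P^1$ with continuous potentials. The function $v=\widetilde U-\widetilde\psi$ is bounded above, because $U-\psi$ is. It therefore extends to a $(K\omega+\Theta)$-psh function on $\mathbb P^1\times X$.

Near the general point of $Z$, the function $v$ is locally bounded off $Z$, since $\widetilde U\ge U$. Taking $\tau=\operatorname{dist}(\cdot,Z)$ and using (4) gives $v\le\log\operatorname{dist}(\cdot,Z)+O(1)$. So Lemma 3.1 applies.

Let $\nu$ be the image on $\mathbb P^1$ of the measure $1_{\{v\le-t\}}\beta_t^n\wedge\omega$, where the constant $t$ will be fixed in Step 3. Since $\beta_t$ has bounded potentials, $\nu$ has no atoms. Lemma 3.1 gives
$$e\le\nu(\mathbb C).\tag{5}$$

*Step 3: the mass in a window.* Fix a window and write $\psi=H+\psi_0$ as in Lemma 4.1(iii). Put
$$Q(x)=1+\varepsilon\int\varphi_6^+(b,x)\,d\lambda(b),$$
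and call $x$ *bad* if $\varepsilon\int N(b,x)\,d\lambda(b)>\eta/16$. Proposition 2.1 holds for every $b$. So Jensen's inequality gives
$$\int_{\text{bad}}Q^nd\mu\le C\varepsilon^p.\tag{6}$$

Let $y\in B(x,2)$ and put $u=U(\cdot,y)-H$. By Lemmas 2.2(iii) and 4.1(i), we have $u\le CQ(x)$ on $\Omega_{3/4}$. By Lemma 4.1(ii) and (iii), we have $-C\le\widetilde\psi-H\le0$ on $\Omega_{1/2}$. Hence
$$v\le CQ(x)\quad\text{on }\Omega_{1/2}\times B(x,2).\tag{7}$$

Suppose that $x$ is not bad, so that $Q(x)\le2$. Since $\lambda(\Omega_{1/2})\ge1/4$, there is a point $b'\in\Omega_{1/2}$ with $\varepsilon N(b',x)\le\eta$ and $\psi_0(b')\ge-C$. By Lemma 2.2(iii), we have $u(b')\ge-C$.

Now apply Lemma 4.1(ii) to $u$ minus its upper bound. It gives a constant $C_4$, independent of $\Lambda$, with the following property. For every $b\in\Omega_{1/2}$ we have $\mathcal M_u(b,r(b))\ge-C_4$, and $dd^cu$ has mass at most $C_4$ on the disc of radius $r(b)$ about $b$.

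Fix $\Lambda\ge C_4$ and $t=C_4+1$. Then $\widetilde U=\mathcal M_U(b,r(b))$ on $\Omega_{1/2}\times B(x,2)$, and so $v\ge-C_4$ there. Thus $\{v\le-t\}$ meets $\Omega_{1/2}\times B(x,2)$ only if $x$ is bad.

For arbitrary $x$, we have on $\Omega_{1/2}\times B(x,2)$
$$\beta_t=K\omega+dd^c\big(\max(v,-t)+\widetilde\psi+\Lambda f\big).$$
By (7) and Lemma 4.1(iv), the function in brackets is a harmonic function of $b$ plus a function bounded by $CQ(x)$.

Use cut-off functions that are products of a function of $\zeta$ and a function on $B(x,2)$. Their Hessians are bounded by $C(\varpi+\omega)$. The $n$ integrations by parts in the proof of CLN then give
$$\int_{\Omega_{1/4}\times B(x,1)}\beta_t^n\wedge\omega\le CQ(x)^n\int_{\Omega_{1/2}\times B(x,2)}(\varpi+\omega)^{n+1}\le\frac{CQ(x)^n}\ell .$$
With (2) and (6), this shows that $\nu(\Omega_{1/4})\le C\varepsilon^pV/\ell$.

*Step 4: conclusion.* By (5), Lemma 4.2 and (3),
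$$e\le C\varepsilon^pV(m+1)\le C\varepsilon^{p+1}\frac Vd\,e\le C\varepsilon^{p+1-n}e .$$
Since $p>n-1$, it follows that $\varepsilon\ge c$. That is, $d\ge cV$. ∎

The lower bound in Theorem A is Theorem B combined with Proposition 1.1. Pulling back lines shows that $\operatorname{cov.gon}X\le\operatorname{irr}X$. The next statement, which needs no expansion, completes the proof of Theorem A.

**Proposition 5.1.** *We have $\operatorname{irr}X\le CV$, with $C$ depending only on $D$.*

*Proof:* By the Kazhdan–Margulis theorem [KM], some conjugate of $\Gamma$ meets a fixed neighbourhood of the identity trivially. Then only boundedly many of its elements move $0$ by less than $3$, and the non-trivial ones stay away from the identity. By compactness, some point of $B(0,1)$ is moved by at least $r_0=r_0(D)>0$ by every $\gamma\ne1$. Move this point to $0$.

On a small ball about $0$, depending only on $D$, we have $|J_\gamma(z)|=e^{\rho(z)-\rho(\gamma z)}\le q<1$ for all $\gamma\ne1$. We also have $\sum_\gamma|J_\gamma|^2\le C$ there, because the translates of a slightly larger ball are disjoint in the bounded domain $D$.

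So for some weight $k=k(D)$, the Poincaré series $\sum_\gamma u^\gamma$ with $u=1,z_1,\dots,z_n$ are uniformly close to $1,z_1,\dots,z_n$ on that ball. They define a dominant rational map to $\mathbb P^n$, of degree at most $(kL)^n=k^nV$. ∎

Finally we return to the Siegel modular threefolds of [SS]. Write $Y=\operatorname{Im}Z$ for $Z$ in the Siegel upper half-plane. For large $y$, the neighbourhood $\{\det Y/Y_{11}>y\}$ of a corank $1$ cusp has volume proportional to $y^{-2}$. Its distance from a fixed compact set is at least $\frac12\log y-O(1)$. So (E2) fails for every $a>2$, and $2$ is exactly $n-1$. The linear bound for moduli of polarised abelian surfaces therefore needs a further argument near those cusps, and we do not prove it here.
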